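\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\cqfd}{\hfill$\blacksquare$\par\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{\bf CONFORMAL INVARIANCE OF THE RANGE OF SUPER-BROWNIAN MOTION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $d\geq 2$, we determine the smooth maps that preserve, up to equivalence, the law of the range of super-Brownian motion under its excursion measure. They are the conformal maps if $d=2$, the M\"obius maps if $d=6$, and the similarities in all other dimensions. The planar case rests on the fact that adding a drift to the spatial motion does not change the null sets of the law of the range.
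\end{abstract}

\section{Introduction}

In this paper we find the dimensions in which the range of super-Brownian motion is conformally invariant up to equivalence of laws. The fine structure of this random set has been studied in detail. Dawson, Iscoe and Perkins \cite{DIP} and Le Gall \cite{LGH} found its exact Hausdorff gauge for $d\geq4$, Duquesne \cite{Du} found its exact packing gauge for $d\geq 5$, and Delmas \cite{De} computed its Minkowski content. These results show that the occupation measure can be read from the range when $d\geq 4$. When $d\leq3$ the range has interior points, and its geometry is carried by its boundary. By Mytnik and Perkins \cite{MP} and Hong, Mytnik and Perkins \cite{HMP}, the boundary has dimension $4-2\sqrt2$ if $d=2$ and $(9-\sqrt{17})/2$ if $d=3$.

None of these gauges or dimensions can tell the range from a smooth image of it. We ask which smooth maps preserve \emph{all} its almost sure properties. For planar Brownian motion, L\'evy's theorem shows that conformal maps do. The time change used there is not available for a branching system, since it alters the branching rate. We prove that the planar range is conformally invariant all the same, and that the only other dimension with this property is six.

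\medskip

We work with the excursion measure of super-Brownian motion, realised by Le Gall's Brownian snake \cite{LG}. Let $\bN_x$ be the excursion measure of the snake started at $x\in\bR^d$, let $\sigma$ be the duration of the excursion, and let $\widehat W$ be the endpoint process. The range and the occupation measure are
$$\cR=\{\widehat W_s\,;\,0\leq s\leq\sigma\}\qquad\text{and}\qquad\langle\cM,g\rangle=\int_0^\sigma g(\widehat W_s)\,ds .$$
For a connected open set $D$ containing $x$, we define a $\sigma$-finite measure on the compact subsets of $D$ by
$$\Lambda_x^D=\bN_x(\cR\in\cdot\;;\;\cR\subset D).$$
A diffeomorphism $f$ is \emph{conformal at} $y$ if its differential $Df(y)$ is an orthogonal matrix times a positive number, denoted by $|f'(y)|$. It is \emph{conformal} if this holds at every point. Conformal maps are holomorphic or antiholomorphic if $d=2$. By Liouville's theorem, they are restrictions of M\"obius maps if $d\geq3$. Our main result is the following.

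\begin{theorem}\label{main}
Let $d\geq2$, let $f:D\to D'$ be a $C^\infty$ diffeomorphism between connected open subsets of $\bR^d$, and let $x_0\in D$. The measures
\begin{equation}\label{two}
f_*\Lambda^D_{x_0}\qquad\text{and}\qquad\Lambda^{D'}_{f(x_0)}
\end{equation}
have the same null sets if and only if one of the following holds:
\begin{itemize}
\item $d\in\{2,6\}$ and $f$ is conformal;
\item $f$ is the restriction of a similarity.
\end{itemize}
\end{theorem}

In dimension six, the invariance is a direct consequence of a classical fact: the equation $\Delta u=4u^2$, which governs hitting probabilities, is then the conformally covariant equation of Loewner and Nirenberg \cite{LN}. In any other dimension, a conformal map that is not a similarity adds a drift to the spatial motion (Lemma \ref{reduc}). The problem is to decide whether this drift can be detected from the range.

Theorem \ref{main} is derived from the next three results. For a smooth compactly supported vector field $b$, let $\bN^b_x$ be the excursion measure of the snake whose spatial motion has generator $L^b=\frac12\Delta+b\cdot\nabla$.

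\begin{theorem}\label{planar}
Let $d=2$. For every $b$ and $x$, the laws of $\cR$ under $\bN^b_x$ and under $\bN_x$ have the same null sets.
\end{theorem}

\begin{theorem}\label{high}
Let $d\geq4$. The measures (\ref{two}) are mutually singular on the class of sets $f(K)$ such that $f$ fails to be conformal at some point of $K$. If $d\neq6$ and $f$ is conformal but is not a similarity, they are mutually singular.
\end{theorem}

\begin{theorem}\label{low}
Let $d\in\{2,3\}$ and assume that the measures (\ref{two}) have the same null sets. Then $f$ is conformal. If $d=3$, then $f$ is a similarity.
\end{theorem}

Absolute continuity for superprocesses with different initial states was studied by Evans and Perkins \cite{EP}. Theorem \ref{planar} concerns a change of the motion, and Girsanov's theorem does not apply directly because the genealogical tree has infinite length. We change the drift only on the branches that can affect the boundary of the range, and we prove that in the plane these branches have finite total length. Heuristically, a branch of spatial size $r$ has length $r^2$, so this should work exactly when the boundary has dimension less than $2$. In dimension three the boundary is too large, and we detect the drift by comparing small sets with balls that have almost the same hitting probabilities. In that dimension we prove that the measures (\ref{two}) are not equivalent; we do not prove that they are singular.

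\medskip

Section \ref{snake} collects the known facts that we use, and Section \ref{conf} turns conformal maps into drifts. Sections \ref{estlow} and \ref{esthigh} contain estimates for $d\leq3$ and $d\geq4$ respectively. Theorems \ref{planar}, \ref{high} and \ref{low} are proved in Section \ref{proofs}, and Theorem \ref{main} in Section \ref{last}.

\section{Notation, definitions and preliminary results}

The letters $c,C$ denote positive constants that may change from line to line. Open and closed balls are denoted by $B(x,r)$ and $\Bb(x,r)$.

\subsection{The Brownian snake}\label{snake}

We use the normalisation of \cite{LG}, which corresponds to the branching mechanism $2u^2$.

\medskip
\noindent$\bullet$ {\it Hitting probabilities} (Dynkin \cite{Dy}; \cite[Chapters V and VI]{LG}). For a closed set $K$, put $u_K(x)=\bN_x(\cR\cap K\neq\emptyset)$. This is the largest nonnegative solution of $\Delta u=4u^2$ in $\bR^d\setminus K$, and it dominates every nonnegative subsolution. We have
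\begin{equation}\label{basic}
u_K\leq u_{K\cup K'}\leq u_K+u_{K'},\qquad u_K\leq C\dist(\cdot,K)^{-2}.
\end{equation}
If $d\leq3$, then $u_{\{0\}}(x)=U(x):=\frac{4-d}{2}|x|^{-2}$, so that $u_K\geq\frac12\dist(\cdot,K)^{-2}$. A difference $w=u_K-u_{K'}$ solves the linear equation
\begin{equation}\label{lin}
\Delta w=4(u_K+u_{K'})\,w ,
\end{equation}
and so it satisfies Harnack's inequality on open sets where it is nonnegative. In particular, $\bN_x(\cR\subset D;\,\cR\cap B\neq\emptyset)>0$ for every ball $B$ contained in a connected open set $D\ni x$.

If $O$ is bounded and open and $g\geq0$ is smooth on a neighbourhood of $\overline O$, then
\begin{equation}\label{vmax}
v^b_{O,g}(x):=\bN^b_x\big(1-\un_{\{\cR\subset O\}}e^{-\langle\cM,g\rangle}\big)\ \text{ is the largest real solution of }\ L^bv=2v^2-g\ \text{ in }O .
\end{equation}
Indeed, take smooth open sets $O_n\uparrow O$ with $\overline O_n\subset O$. By the comparison principle, the nonnegative solution in $O_n$ with a large constant boundary value dominates any given real solution in $O$. Letting the boundary value and then $n$ tend to infinity in Dynkin's exit measure representation gives $v^b_{O,g}$.

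\medskip
\noindent$\bullet$ {\it Occupation measure.} Let $d\geq4$ and $G=(-\frac12\Delta)^{-1}$. The measure $\cM$ is diffuse and its support is $\cR$. Its moments $\mu_I(x)=\bN_x(\prod_{i\in I}\langle\cM,g_i\rangle)$ are given by
\begin{equation}\label{moments}
\mu_{\{i\}}=Gg_i,\qquad\mu_I=4\sum_{\{J,I\setminus J\}}G(\mu_J\,\mu_{I\setminus J}),
\end{equation}
where the sum runs over the partitions of $I$ into two nonempty parts \cite[Chapter IV]{LG}. Thus $\mu_I$ is a sum over binary trees with leaf set $I$. We recover $\cM$ from $\cR$ by means of the following two theorems, which hold $\bN_x$-a.e.\ with deterministic positive constants.
\begin{itemize}
\item[(O1)] (Duquesne \cite{Du}.) If $d\geq5$, then $\cM$ is a constant multiple of the restriction to $\cR$ of the packing measure with gauge $r^4(\log\log1/r)^{-3}$.
\item[(O2)] (Delmas \cite{De}.) If $d=4$, then $\log(1/\varepsilon)\un_{\{\dist(y,\cR)\leq\varepsilon\}}dy$ converges weakly to a constant multiple of $\cM$ as $\varepsilon\to0$.
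\end{itemize}

\noindent$\bullet$ {\it Growth of the Brownian tree.} Let $\cT$ be the genealogical tree of the snake under It\^o's measure $N$. We write $\ell$ for its length measure, $|y|$ for the height of $y\in\cT$, and $[\![y]\!]$ for the ancestral line of $y$. Let $Z$ be Brownian motion indexed by $\cT$. It is H\"older continuous for the tree distance with any exponent less than $1/2$ \cite[Section 6]{DLG}. The range under $\bN^b_x$ is $W(\cT)$, where
\begin{equation}\label{sde}
W(y)=x+Z(y)+\int_{[\![y]\!]}b(W)\,d\ell .
\end{equation}
Let $\cT(q)$ be the subtree spanned by the root and by Poisson points with intensity $2q^2$ times the mass measure; it is empty if there is no such point. These trees are coupled so as to increase with $q$, and their union is dense. We recall the following from Pitman and Winkel \cite{PW} and Duquesne and Winkel \cite{DW}.
\begin{itemize}
\item[(T1)] $N(\cT(q)\neq\emptyset)=q$. Given this event, $\cT(q)$ is a binary Galton--Watson tree in continuous time, with birth rate $2q$ and death rate $2q$.
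\item[(T2)] Let $q<q'$. Given the trees up to $\cT(q)\neq\emptyset$, we get $\cT(q')$ by grafting independent binary Galton--Watson trees at the points of a Poisson process on $\cT(q)$ with intensity $4(q'-q)\ell$. These trees have birth rate $2(q'-q)$ and death rate $2(q'+q)$. The expected length added per unit length is $q'/q-1$.
\item[(T3)] Given $\cT(q)\neq\emptyset$, the number of components of $\cT\setminus\cT(q)$ of height greater than $h$ has mean $8q\,\ell(\cT(q))/(e^{4qh}-1)$.
\end{itemize}

\subsection{Conformal maps and drifts}\label{conf}

Let $f:D\to D'$ be conformal. We set $\Phi=\log|f'|$ and
$$b_f=\tfrac12(d-6)\nabla\Phi,\qquad c_f=(4-d)|\nabla\Phi|^2-\Delta\Phi .$$
For every $C^2$ function $u$ we have $\Delta(u\circ f)+(d-2)\nabla\Phi\cdot\nabla(u\circ f)=|f'|^2(\Delta u)\circ f$. Hence
\begin{equation}\label{cov}
(L^{b_f}+c_f)\big(|f'|^2\,u\circ f\big)=|f'|^4\,(\tfrac12\Delta u)\circ f .
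\end{equation}
Both $b_f$ and $c_f$ vanish if $f$ is a similarity. They also vanish if $d=6$, since for a M\"obius map with pole $z$ we have $c_f(x)=(12-2d)|x-z|^{-2}$.

\begin{lemma}\label{reduc}
Let $D_0$ be an open set with compact closure in $D$, let $x\in D_0$, and let $b$ be a smooth compactly supported vector field equal to $b_f$ on $D_0$. Then $\bN^b_x(f(\cR)\in\cdot\,;\cR\subset D_0)$ and $\bN_{f(x)}(\cR\in\cdot\,;\cR\subset f(D_0))$ have the same null sets. If $d=6$ or if $f$ is a similarity, then
\begin{equation}\label{exact}
f_*\Lambda^D_x=|f'(x)|^2\,\Lambda^{D'}_{f(x)} .
\end{equation}
\end{lemma}
\pf choose a constant $k\geq0$ such that $g:=k|f'|^4+\frac14L^bc_f+\frac18c_f^2$ is nonnegative near $\overline D_0$. Let $O\subset D_0$ be open. By (\ref{cov}), the map $u\mapsto|f'|^2u\circ f-c_f/4$ is an increasing bijection from the solutions of $\frac12\Delta u=2u^2-k$ in $f(O)$ onto the solutions of $L^bv=2v^2-g$ in $O$. By (\ref{vmax}), it sends $v^0_{f(O),k}$ to $v^b_{O,g}$. We apply this to $O$ and to $O\cap B$, where $B$ is a small ball centred at $x\in O$, and subtract:
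$$|f'(x)|^2\,\bN_{f(x)}\big(e^{-k\sigma};\,\cR\subset f(O),\,\cR\not\subset f(B)\big)=\bN^b_x\big(e^{-\langle\cM,g\rangle};\,\cR\subset O,\,\cR\not\subset B\big).$$
Both sides are finite, and the classes $\{K:K\subset O\}$ form a $\pi$-system that generates the Borel $\sigma$-field. Letting $B$ shrink, we see that the two weighted laws agree. This proves the first claim. If $b_f$ and $c_f$ vanish, we take $k=0$ and let $D_0\uparrow D$ to get (\ref{exact}). \cqfd

\subsection{Estimates in dimensions two and three}\label{estlow}

In this section $d\in\{2,3\}$. We set $\lambda=4(4-d)$, so that $8U=\lambda|x|^{-2}$. Let $p$ be the positive root of $p(p+2-d)=\lambda$, which is the exponent that appears in \cite{MP}, and let $\alpha=p-2$. We also fix an auxiliary exponent $\beta$:
$$\alpha=0.828\ldots,\ \ \beta=1.1\quad\text{if }d=2;\qquad\alpha=0.561\ldots,\ \ \beta=1.6\quad\text{if }d=3 .$$
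In both cases $\alpha<\beta<p$, $\ 2+\beta<2p$ and $2\beta<d+\alpha$. If $d=3$, then moreover $\beta>1+\alpha$.

All comparisons in this section use the following maximum principle. It requires no boundary condition on $K$ or at infinity.

\begin{lemma}\label{maxp}
Let $K$ be closed and nonempty, let $O$ be open, and let $V\geq c\dist(\cdot,K)^{-2}$ be continuous on $O\setminus K$. Let $w\in C^2(O\setminus K)$ be bounded above, with $\Delta w\geq Vw$ on $\{w>0\}$ and $\limsup w\leq0$ at every point of $\partial O\setminus K$. Then $w\leq0$.
\end{lemma}
\pf start a Brownian motion $\xi$ in $\{w>0\}$ and let $\tau$ be its exit time. The process $w(\xi_t)\exp(-\frac12\int_0^tV(\xi_s)ds)$ is a bounded submartingale on $[0,\tau)$. We get a contradiction by checking that it tends to $0$ as $t\uparrow\tau$. If $\xi_\tau\notin K$, then $w(\xi_t)\to0$. If $\xi_\tau\in K$, then $\int^\tau V(\xi_s)ds=\infty$ by L\'evy's modulus of continuity. If $\tau=\infty$, the integral diverges by the law of the iterated logarithm. \cqfd

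Fix $x$ and $r$, write $s$ for the distance to $x$, and put $h_\gamma=(s+r)^{-\gamma}$. Then
\begin{equation}\label{barrier}
\big(\lambda(s+r)^{-2}-\Delta\big)h_\gamma=\Big(\lambda-\gamma(\gamma+2-d)+(d-1)\gamma\frac rs\Big)h_{\gamma+2}.
\end{equation}
The bracket is nonnegative if $\gamma=p$, and it is at least $c$ if $0<\gamma<p$. Let $A,A'\subset\Bb(x,r)$ be nonempty and compact, and let $F$ be closed. The potential in the equation (\ref{lin}) for $w=u_{A\cup F}-u_{A'\cup F}$ is at least $\lambda(s+r)^{-2}$, and $|w|\leq u_A+u_{A'}$. Thus Lemma \ref{maxp} gives
\begin{equation}\label{decay}
|w|\leq C\,(s_1/s)^p\sup_{s=s_1}|w|\qquad\text{for }s\geq s_1\geq2r .
\end{equation}

\begin{lemma}\label{expand}
For every nonempty compact set $K$, there are $m(K)\geq0$ and $a(K)\in\bR^d$ such that
$$u_K(x)=U(x)+m(K)|x|^{-p}+(4-d)\,\frac{a(K)\cdot x}{|x|^4}+O(|x|^{-3.1})\qquad\text{as }|x|\to\infty .$$
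If $T$ is a similarity with ratio $t$, then $m(TK)=t^\alpha m(K)$ and $a(TK)=Ta(K)$. For $K,K'\subset\Bb(0,1)$, put $w=u_K-u_{K'}$ and $\|w\|=\max_{|x|=2}|w|$. The following statements hold for $|x|\geq2$, with constants that only depend on $d$.
\begin{itemize}
\item[(i)] $|m(K)-m(K')|+|a(K)-a(K')|\leq C\|w\|$, and
$$w(x)=(m(K)-m(K'))|x|^{-p}+O(\|w\|\,|x|^{-3}).$$
\item[(ii)] If $m(K)=m(K')$ and $a(K)=a(K')$, then $|w(x)|\leq C|x|^{-2-\beta}$.
\item[(iii)] If $K'\subset K$, then $m(K)-m(K')\geq c\|w\|$.
\end{itemize}
\end{lemma}
\pf let $s=|x|$. The decaying solutions of $(\Delta-\lambda s^{-2})w=0$ whose angular part is a spherical harmonic of degree $j$ behave like $s^{-p_j}$, where $p_j(p_j+2-d)=\lambda+j(j+d-2)$. Thus $p_0=p$ and $p_1=3$, while $p_2=3.46\ldots$ if $d=2$ and $p_2=3.70\ldots$ if $d=3$.

Let $3<\gamma<p_2$. Suppose that $|w|\leq M$ and $|(\Delta-\lambda s^{-2})w|\leq Ms^{-\gamma-2}$ on $\{s\geq2\}$. We claim that
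\begin{equation}\label{linear}
w=m\,s^{-p}+(4-d)\,a\cdot x\,s^{-4}+O(Ms^{-\gamma}),\qquad|m|+|a|\leq CM .
\end{equation}
For the components of degree $0$ and $1$, this follows by solving an Euler equation; the growing solutions are excluded because $w$ is bounded. Let $y(s)$ be the $L^2$ average of the remaining part on the sphere of radius $s$. In the weak sense,
$$y''+(d-1)y'/s-(\lambda+2d)y/s^2\geq-CMs^{-\gamma-2}.$$
As $\gamma<p_2$, comparison gives $y\leq CMs^{-\gamma}$. Interior elliptic estimates make this bound pointwise, which proves (\ref{linear}).

Now let $w=u_K-u_{K'}$. By (\ref{decay}), $|w|\leq C\|w\|s^{-p}$, and $\|w\|\leq C$ by (\ref{basic}). The case $K'=\{0\}$ shows that $u_K=U+O(s^{-p})$. Hence, in general,
$$|(\Delta-\lambda s^{-2})w|\leq Cs^{-p}|w|\leq C\|w\|s^{-2p}.$$
Since $2p-2>3.1$, we may apply (\ref{linear}) with $\gamma=3.1$. This gives the expansion of $u_K$ and (i). The transformation rules follow from $u_{TK}\circ T=t^{-2}u_K$ and $\nabla U=-(4-d)x\,s^{-4}$. Under the assumption of (ii), we have $|w|\leq Cs^{-3.1}$, which is the claim if $d=2$. If $d=3$, we apply (\ref{linear}) again with $\gamma=3.6<1.1+p$.

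To prove (iii), note that the potential in (\ref{lin}) is at most $\lambda s^{-2}+Cs^{-p}$. Therefore $s^{-p}+C's^{-p-\alpha}$ is a subsolution on $\{s\geq s_0\}$ if $C'$ and then $s_0$ are large. Harnack's inequality gives $w\geq c\|w\|$ on $\{s=s_0\}$. Hence $w\geq c\|w\|s^{-p}$ for $s\geq s_0$. Taking for $K'$ a point of $K$ also shows that $m(K)\geq 0$. \cqfd

By (iii), $m$ is positive on two-point sets, and hence on every compact set $K$ with at least two points. For such a set, we call \emph{equivalent ball} the closed ball $\mathsf B(K)$ with centre $a(K)$ such that $m(\mathsf B(K))=m(K)$.

\medskip

We next define a statistic that compares two families of small sets. Let $D$ be connected and open, $E=\bR^d\setminus D$ and $x_0\in D$. Let $Q\subset D$ be a compact set of positive volume with $4\operatorname{diam}Q\leq\dist(Q,E\cup\{x_0\})$, and let $\varphi>0$ be continuous on $Q$. Let $r$ tend to $0$ along a sequence. For each $r$ and each $x\in Q$, let $A_x,A'_x\subset\Bb(x,r)$ be nonempty compact sets that depend measurably on $x$. We set
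\begin{equation}\label{stat}
\psi_x=\un_{\{\cR\cap A_x\neq\emptyset\}}-\un_{\{\cR\cap A'_x\neq\emptyset\}}\qquad\text{and}\qquad S=\int_Q\varphi(x)\psi_x\,dx .
\end{equation}
For $\theta=\theta(r)\in[0,1]$, put $\omega(s)=\theta(r/s)^\alpha+(r/s)^\beta$. We consider two assumptions, both uniform in $x\in Q$, in which $s$ is the distance to $x$.
\begin{itemize}
\item[(H1)] $|u_{A_x}-u_{A'_x}|\leq Cs^{-2}\omega(s)$ for $s\geq2r$.
\item[(H2)] There is $c_0>0$ such that, for each fixed $s>0$ and all small enough $r$, we have $u_{A_x}-u_{A'_x}\geq c_0s^{-2}\omega(s)$ on the sphere of radius $s$.
\end{itemize}

\begin{lemma}\label{second}
Under {\rm(H1)}, $\bN_{x_0}(S^2;\cR\subset D)\leq C\omega(1)^2$. Under {\rm(H1)} and {\rm(H2)}, we have $\bN_{x_0}(S\geq c\,\omega(1);\cR\subset D)\geq c$ for small $r$.
\end{lemma}
\pf if $u_1,\ldots,u_4$ solve $\Delta u=4u^2$, then $\delta=u_1-u_2-u_3+u_4$ satisfies
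\begin{equation}\label{double}
\Delta\delta=V\delta+\Sigma,\qquad V=4(u_1+u_2),\qquad\Sigma=4(u_3-u_4)(u_1-u_3+u_2-u_4).
\end{equation}
In the two uses of (\ref{double}) below, $\delta$ is bounded by (\ref{basic}).

\medskip
\noindent$\bullet$ {\it Step I: adding a distant set.} Write $A=A_x$ and $A'=A'_x$. Let $\rho\geq10r$ and let $F$ be closed with $\dist(x,F)\geq\rho/2$. We take $(u_1,\ldots,u_4)=(u_{A\cup F},u_{A'\cup F},u_A,u_{A'})$ on $\{s>2r\}$. For $s\leq\rho/4$, the differences $u_1-u_3$ and $u_2-u_4$ lie between $0$ and $u_F\leq C\rho^{-2}$. So $|\Sigma|\leq C\rho^{-2}s^{-2}\omega(s)$ there, and $|\delta|\leq C\rho^{-2}$ on $\{s=2r\}$. For $s\geq\rho/4$, we have $|\Sigma|\leq V|u_3-u_4|\leq CV\rho^{-2}\omega(\rho)$.

By (\ref{barrier}), a large multiple $H$ of $\rho^{-2}(\omega(s+r)+\omega(\rho))$ satisfies $(V-\Delta)H\geq|\Sigma|$. It dominates $|\delta|$ on $\{s=2r\}$ because $\omega(3r)\geq3^{-\beta}$. Lemma \ref{maxp} gives
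\begin{equation}\label{stepone}
\big|(u_{A\cup F}-u_{A'\cup F})-(u_A-u_{A'})\big|\leq C\rho^{-2}\omega(s),\qquad2r\leq s\leq\rho/4 .
\end{equation}
Combining this with (H1) and (\ref{decay}), we get
\begin{equation}\label{single}
|u_{A\cup F}-u_{A'\cup F}|\leq
\begin{cases}Cs^{-2}\omega(s)&\text{if }2r\leq s\leq\rho/4,\\ C\rho^{-2}\omega(\rho)(\rho/s)^p&\text{if }s\geq\rho/4.\end{cases}
\end{equation}

\noindent$\bullet$ {\it Step II: the second moment.} Let $x,y\in Q$ with $\rho=|x-y|\geq10r$, and let $s_x,s_y$ be the distances to $x$ and $y$. We now take for $u_1,\ldots,u_4$ the hitting functions of the sets
$$A_x\cup A_y\cup E,\qquad A'_x\cup A_y\cup E,\qquad A_x\cup A'_y\cup E,\qquad A'_x\cup A'_y\cup E .$$
Then $\bN_{x_0}(\psi_x\psi_y;\cR\subset D)=-\delta(x_0)$. We work on $\{s_x>2r,\,s_y>2r\}$. The bound (\ref{single}) applies around $x$ to $u_1-u_2$ and $u_3-u_4$, and around $y$ to $u_1-u_3$ and $u_2-u_4$. It shows that $|\delta|\leq C\rho^{-2}\omega(\rho)$ on the two boundary spheres. Since $2p\geq2+\beta$, it also shows that
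$$|\Sigma|\leq C\rho^{-2}\omega(\rho)\big(s_x^{-2}\omega(s_x)+s_y^{-2}\omega(s_y)\big).$$
The potential $V$ dominates both $\lambda(s_x+r)^{-2}$ and $\lambda(s_y+r)^{-2}$. As in Step I, we obtain
$$|\delta|\leq C\rho^{-2}\omega(\rho)\big(\omega(s_x+r)+\omega(s_y+r)\big).$$
In particular, $|\delta|\leq C\rho^{-2}\omega(\rho)^2$ on $\{s_x=2\rho\}$. Outside this sphere, (\ref{single}) gives $|\Sigma|\leq C\rho^{-4}\omega(\rho)^2(\rho/s_x)^{2p}$. There we have $r/s_x\leq1/20$, so the bracket in (\ref{barrier}) is less than $-2$ for $\gamma=2p-2$. Hence a large multiple of
$$\rho^{-2}\omega(\rho)^2\big(2\rho^ph_p-\rho^{2p-2}h_{2p-2}\big)$$
is a barrier for $|\delta|$ on $\{s_x\geq2\rho\}$. We conclude that $|\delta(x_0)|\leq C\rho^\alpha\omega(\rho)^2$.

If $\psi_x\neq0$, then $\cR$ meets $\Bb(x,r)$ and misses one of two fixed points of this ball. By (\ref{decay}), this has measure at most $Cr^\alpha$. We use this bound when $|x-y|<10r$. As $2\beta<d+\alpha$,
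$$\bN_{x_0}(S^2;\cR\subset D)\leq Cr^{d+\alpha}+C\int_0^{\operatorname{diam}Q}\rho^{d-1+\alpha}\omega(\rho)^2d\rho\leq C\omega(1)^2 .$$

\noindent$\bullet$ {\it Step III: the first moment.} We have $\bN_{x_0}(\psi_x;\cR\subset D)=w(x_0)$, where $w=u_{A_x\cup E}-u_{A'_x\cup E}$. We apply (\ref{stepone}) with $F=E$ and with $\rho$ fixed. Together with (H2), it gives $w\geq(c_0s^{-2}-C)\omega(s)\geq c\,\omega(1)$ on a sphere around $x$ of small fixed radius $s$. By Lemma \ref{maxp}, $w\geq0$ outside this sphere. There, the potential in (\ref{lin}) is bounded on compact subsets of $D$, uniformly in $r$. Since $D$ is connected, the Feynman--Kac formula yields $w(x_0)\geq c\,\omega(1)$, uniformly in $x\in Q$.

Thus $\bN_{x_0}(S;\cR\subset D)\geq c\,\omega(1)$. Moreover, $S$ vanishes unless $\cR$ meets a fixed small neighbourhood of $Q$, which is an event of finite measure. The second claim follows from Step II and the Cauchy--Schwarz inequality. \cqfd

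The last estimate of this section concerns a point placed inside a sphere with a small hole. Let $d=3$, let $\bS$ be the unit sphere and let $o=(0,0,1)$. Let $K_0$ be $\bS$ minus a nonempty open cap contained in $B(o,\delta)$. For $|y|<1$, we put
$$w_y=u_{K_0\cup\{y\}}-u_{K_0}.$$
By Harnack's inequality, $w_y$ is positive off $K_0\cup\{y\}$.

\begin{lemma}\label{cavity}
{\rm(i)} Let $Y\subset B(0,1)$ be compact and let $\eta>0$. If $\delta$ is small enough, then for all $y,y'\in Y$ the ratio $w_y/w_{y'}$ varies by a factor at most $1+\eta$ on $\{|x|>1\}$.

\noindent{\rm(ii)} Let $1-|y|^2=|y-o|^2=s^2$. If $s$ is small enough, and then $\delta$ is small enough, we have $w_y\geq2w_0$ on $\{|x|>1\}$.
\end{lemma}
\pf write $u=u_{K_0}$. For $2\delta<t\leq1/2$, let $\Omega_t=\{|x|>1\}\cup(B(o,t)\setminus K_0)$. The part of its boundary outside $K_0$ is $\Pi_t=\{|x|<1,\,|x-o|=t\}$.

\medskip
\noindent$\bullet$ {\it Step I: linearisation.} Let $t\leq|y-o|/10$. On $\Pi_t$, we have $w_y\leq u_{\{y\}}\leq2|y-o|^{-2}$ and $u\geq1/(8t^2)$. So $w_y\leq\vartheta u$ there, with $\vartheta=16t^2/|y-o|^2<1/2$. Let $P=P_y$ be the bounded solution of $\Delta P=8uP$ in $\Omega_t$ given by the Feynman--Kac formula, with boundary values $w_y$ on $\Pi_t$ and $0$ on $K_0$. Since $\Delta w_y=8uw_y+4w_y^2$ and $\Delta u\leq8u^2$, Lemma \ref{maxp} gives $w_y\leq P\leq\vartheta u$.

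Put $F=(1-\vartheta)P+P^2/u$, so that $F\leq P$. The function $(P,u)\mapsto P^2/u$ is convex, and hence $\Delta(P^2/u)\geq2P\Delta P/u-P^2\Delta u/u^2=12P^2$. It follows that $\Delta F\geq8uF+4F^2$, and Lemma \ref{maxp} gives $F\leq w_y$. We have proved
\begin{equation}\label{linearise}
(1-\vartheta)P_y\leq w_y\leq P_y\qquad\text{in }\Omega_t .
\end{equation}

\noindent$\bullet$ {\it Step II: proof of (i).} Ancona's boundary Harnack principle \cite{An} (see also \cite{AM}) applies to $\Delta-V$ in a Lipschitz domain when $0\leq V\leq A\dist(\cdot,\partial)^{-2}$, with constants that only depend on $A$ and on the Lipschitz character of the domain. Here $8u\leq C(1-|x|)^{-2}$ in the unit ball. Together with Harnack chains, this provides an absolute constant $C_*$ with the following property. If $4\delta\leq\tau\leq1/4$, and if $P,P'$ are positive solutions of $\Delta P=8uP$ in $\{|x|<1,\,\tau/2<|x-o|<2\tau\}$ that vanish continuously on $\bS$, then
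\begin{equation}\label{bhp}
\sup_{\Pi_\tau}P/P'\leq C_*\inf_{\Pi_\tau}P/P' .
\end{equation}

Let $m_\tau$ and $M_\tau$ be the infimum and the supremum of $P_y/P_{y'}$ on $\Pi_\tau$. By Lemma \ref{maxp}, they bound this ratio throughout $\Omega_\tau$. By (\ref{bhp}), $M_{t/2}\leq C_*m_{t/2}$. Applying (\ref{bhp}) to $P_y-m_\tau P_{y'}$ and $P_{y'}$ on $\Pi_{\tau/2}$, we find
$$M_{\tau/2}-m_{\tau/2}\leq(1-1/C_*)(M_\tau-m_\tau).$$
So the relative oscillation of $P_y/P_{y'}$ on $\{|x|>1\}$ tends to $0$ with $\delta/t$. Taking $t$ small in (\ref{linearise}), and then $\delta$ small, proves (i).

\medskip
\noindent$\bullet$ {\it Step III: proof of (ii).} Take $t=s/10$ and $x_s=(1-s/20)\,o\in\Pi_{t/2}$. By (\ref{linearise}) and (\ref{bhp}), $w_y/w_0\geq c\,w_y(x_s)/w_0(x_s)$ on $\{|x|>1\}$, where $c$ is absolute.

Inside the ball, $w_y$ converges to $\bar w_y=u_{\bS\cup\{y\}}-u_\bS$ as $\delta\to0$. Indeed, the error is at most $2(u_\bS-u)$. At the origin, this tends to $0$ because $\bN_0(\cR\cap\bS=\{o\})=0$: the rotated copies of this event are disjoint and lie in an event of finite measure. Harnack's inequality extends the convergence to the whole ball. It thus suffices to show that
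\begin{equation}\label{exponents}
\bar w_0(x_s)\leq Cs^3\qquad\text{and}\qquad\bar w_y(x_s)\geq c\,s^2 .
\end{equation}

Let $\nu=1-|x|^2$, so that $\Delta\nu^k=(4k(k-1)|x|^2-6k\nu)\nu^{k-2}$. The functions $3\nu^{-2}$ and $6\nu^{-2}$ are a subsolution and a supersolution of $\Delta u=4u^2$. Rescaling the latter to slightly smaller balls, we get $24\nu^{-2}\leq8u_\bS\leq48\nu^{-2}$. Since $\Delta\nu^3\leq24\nu^{-2}\nu^3$, Lemma \ref{maxp} gives $\bar w_0\leq C\nu^3$ for $|x|\geq1/2$. This is the first bound in (\ref{exponents}).

For the second bound, let $g$ be a M\"obius map of the unit ball with $g(y)=0$, and put
$$\chi=\nu\circ g=\frac{s^2\nu}{|x-y|^2+s^2\nu},\qquad\Psi=|g'|^{1/2}\chi^5=\chi^{11/2}\nu^{-1/2}.$$
We have $\Delta\nu^5\geq69\nu^{-2}\nu^5$ on $\{\nu\leq1/10\}$. As $\Psi$ is the Kelvin transform of $\nu^5$, it satisfies $\Delta\Psi\geq69\nu^{-2}\Psi$ on $\{\chi\leq1/10\}$. Let $F=\varepsilon s^{-3}\Psi$ with $\varepsilon\leq1/2$. From $\chi\leq\min(1,4s^2/\nu)$ we get $F\leq4\nu^{-2}$. Hence $\Delta F\geq8u_\bS F+4F^2$ on $\{\chi\leq1/10\}$.

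The set $\{\chi=1/10\}$ is a hyperbolic sphere of fixed radius around $y$, on which $F\leq C\varepsilon s^{-4}$. On the other hand, $\bar w_y\geq u_{\{y\}}-u_\bS\geq s^{-4}$ at distance $s^2/10$ from $y$. By Harnack's inequality, $\bar w_y\geq c\,s^{-4}$ on $\{\chi=1/10\}$. So for a small absolute $\varepsilon$, Lemma \ref{maxp} gives $\bar w_y\geq F$ on $\{\chi\leq1/10\}$. At $x_s$, both $\nu$ and $\chi$ are of order $s$, and $F(x_s)\geq c\,s^2$. \cqfd

\subsection{Estimates in dimensions $d\geq4$}\label{esthigh}

Let $d\geq4$ and let $Q$ be a compact set that does not contain $x_0$. For a function $k$ on $\bR^d$, we write $k^{x,r}(y)=r^{-4}k((y-x)/r)$. With this normalisation,
$$G(k_1^{x,r})\,G(k_2^{x,r})=(Gk_1\,Gk_2)^{x,r}.$$
Let $\zeta(z)=(1+|z|)^{-2d}$. By induction in (\ref{moments}), the moments of $\langle\cM,\zeta\rangle$ under $\bN_z$ are $O((1+|z|)^{2-d})$ if $d\geq5$. If $d=4$, the same bound holds up to a power of $\log(2+|z|)$. By scaling, for every $n\geq1$ and uniformly in $x\in Q$,
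\begin{equation}\label{mombound}
\bN_{x_0}\big(\langle\cM,\zeta^{x,r}\rangle^n\big)\leq\begin{cases}Cr^{d-4}&\text{if }d\geq5,\\ C(\log1/r)^C&\text{if }d=4.\end{cases}
\end{equation}

The \emph{spectrum} of a function is the support of its Fourier transform. Let $I$ have two or three elements, and let $(k_i)_{i\in I}$ be complex Schwartz functions with compact spectra. We assume that, for each nonempty proper subset $J$ of $I$, the sum of the spectra of the $k_i$, $i\in J$, stays away from the origin. Then
\begin{equation}\label{defF}
F_{\{i\}}=k_i,\qquad F_J=4\sum_{\{J',J\setminus J'\}}GF_{J'}\;GF_{J\setminus J'}
\end{equation}
defines Schwartz functions for all $J\subset I$, and $GF_J$ is a Schwartz function if $J\neq I$. We write $F[k]=F_I$.

\begin{lemma}\label{wave}
Let the $k_i$ depend on $r$ and measurably on $x\in Q$. Assume that they stay bounded in the Schwartz space and satisfy the spectral condition uniformly. Then, for every bounded $\varphi$ and every $\eta>0$,
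$$\Big\|\int_Q\varphi(x)\Big(\prod_{i\in I}\langle\cM,k_i^{x,r}\rangle-\langle\cM,F[k]^{x,r}\rangle\Big)dx\Big\|_{L^2(\bN_{x_0})}=O(r^{d-2-\eta}).$$
\end{lemma}
\pf denote the expression in parentheses by $\Psi_x$. By (\ref{mombound}), the pairs with $|x-y|\leq r^{1-\eta/d}$ contribute $O(r^{2d-4-2\eta})$ to $\iint|\bN_{x_0}(\Psi_x\overline\Psi_y)|\,dx\,dy$.

For the other pairs, we expand $\bN_{x_0}(\Psi_x\overline\Psi_y)$ by (\ref{moments}). Let $X$ and $Y$ be the copies of $I$ attached to $x$ and $y$. In a binary tree with leaf set $X\cup Y$, call \emph{clade} the set of leaves above a vertex. Replacing the product over $X$ by $\langle\cM,F[k]^{x,r}\rangle$ amounts to keeping only the trees in which $X$ is a clade, and likewise for $Y$. By inclusion--exclusion, $\bN_{x_0}(\Psi_x\overline\Psi_y)$ is the sum over the trees in which neither $X$ nor $Y$ is a clade.

In such a tree, take a minimal clade that meets both $X$ and $Y$. It is the union of two clades $J\subsetneq X$ and $J'\subsetneq Y$. The corresponding factors $\mu_J$ and $\mu_{J'}$ are rescaled Schwartz functions, centred at $x$ and at $y$. Their product is at most $C_nr^n\zeta^{x,r}$ for every $n$. By (\ref{mombound}) and H\"older's inequality, the contribution of the whole tree is then smaller than any power of $r$. \cqfd

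\section{Proof of the results}\label{proofs}

\subsection{Proof of Theorem \ref{planar}}

Let $b$ and $b'$ be smooth compactly supported vector fields on $\bR^2$. By symmetry, it suffices to show that the law of $\cR$ under $\bN^b_x$ is absolutely continuous with respect to its law under $\bN^{b'}_x$. Let $\eta=1/1000$, and let $\kappa\geq2$ be a large constant, chosen in Lemma \ref{cover}. We set
$$r_n=\kappa^{-n},\qquad\rho_n=r_n^{1-\eta},\qquad q_n=r_n^{-2},\qquad T_n=\cT(q_n),\qquad\Gamma_n=\tfrac12r_n\mathbb Z^2 .$$
The passage from $T_n$ to $T_{n+1}$ is called \emph{step} $n$. The events $\{T_{n_0}\neq\emptyset\}$ have finite measure and exhaust $N$. So we fix $n_0$ and work under $\bP=N(\,\cdot\mid T_{n_0}\neq\emptyset)$. Let $\cG_n$ be generated by $T_{n_0},\ldots,T_n$ and by the restriction of $Z$ to $T_n$.

An \emph{embedding} is a process $X$ on $\cT$ defined as in (\ref{sde}), except that the drift is allowed to vary as follows. On $T_{n_0}$ it is $b$. On each tree grafted at step $n$ it is either $b$ or $b'$, and the choice is a $\cG_n$-measurable function of the grafting point. The embedding that always uses $b$ is $W$. We say that $z\in\Gamma_n$ is \emph{$X$-heavy} if
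$$\ell\{y\in T_n:|X(y)-z|<r_n\}\geq r_n\rho_n .$$

\begin{lemma}\label{cover}
If $\kappa$ is large enough, there is a sequence $\varepsilon_j\to0$ with the following property. For every embedding $X$, with probability at least $1-\varepsilon_j$, we have $B(z,r_n)\subset X(\cT)$ for all $n\geq j$ and all $X$-heavy $z\in\Gamma_n$.
\end{lemma}
\pf let $z\in\Gamma_n$ be $X$-heavy, and let $l\geq r_n\rho_n$ be the length in the definition. Let $z'\in\Gamma_{n+1}$ with $|z'-z|\leq2r_n$. Consider the trees grafted at step $n$ at points whose position is in $B(z,r_n)$, and let $Y$ be the total length that they spend in $B(z',r_{n+1})$. Given $\cG_n$, this is a Poisson sum of nonnegative terms. By (T2) and the Gaussian lower bound for the two diffusions, its mean is at least
$$4(q_{n+1}-q_n)\,l\int_{r_n^2}^{2r_n^2}e^{-4q_nt}\,c\,\frac{r_{n+1}^2}{r_n^2}\,dt\geq c_1l ,$$
where $c_1$ does not depend on $\kappa\geq2$. We fix $\kappa$ so that $c_1r_n\rho_n\geq2r_{n+1}\rho_{n+1}$.

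The length of a grafted tree has second moment at most $Cr_n^4$, so the conditional variance of $Y$ is at most $Cr_n^2l$. A nonnegative Poisson sum with mean $m$ and variance $v$ is less than $m/2$ with probability at most $e^{-m^2/8v}$. Hence $z'$ is $X$-heavy, except with conditional probability at most $\exp(-cr_n^{-\eta})$.

All embeddings lie in one random ball $B(x,R)$ with $R<\infty$. We take a union bound over $n\geq j$, over $z\in B(x,n)$ and over $z'$. Except with probability
$$\varepsilon_j=\bP(R>j-1)+C\sum_{n\geq j}n^2r_n^{-2}\exp(-cr_n^{-\eta}),$$
heaviness passes from $z$ to $z'$ for all such pairs and all $n\geq j$. On this event, let $v\in B(z,r_n)$ with $z$ heavy. For $k>n$, choose $z_k\in\Gamma_k$ within distance $r_k$ of $v$. By induction every $z_k$ is heavy. So $v$ belongs to the compact set $X(\cT)$. \cqfd

We say that $y\in T_n$ is \emph{buried at step} $n$ if every point of $\Gamma_n$ within distance $5\rho_n$ of $W(y)$ is $W$-heavy. Let $E_n$ be the set of points of $T_n$ that are not buried at step $n$. The following estimate is where the dimension matters.

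\begin{lemma}\label{exposed}
Almost surely, $\sum_n\ell(E_n)<\infty$.
\end{lemma}
\pf we take $n$ large and drop it from $r$, $\rho$ and $q$. Let $\xi$ be the diffusion with generator $L^b$. Fix $z\in\Gamma_n$, let $s$ be the distance to $z$, and put
$$l_z=\ell\{y\in T_n:|W(y)-z|<r\},\qquad w(x')=\bN^b_{x'}\big(1-e^{-l_z/(r\rho)}\big).$$

\noindent$\bullet$ {\it Step I: a lower bound for $w$.} By (T1), $L^bw=2w^2$ on $\{s>r\}$. Suppose that the tree starts on $\{s=r\}$. Given $T_n\neq\emptyset$, with probability at least $c$ the first individual spends time $r^2/4$ in $B(z,r)$. Hence $w\geq c/(r\rho)$ on this circle. Let
$$v=\frac{3}{4s(s+A)},\qquad A=C_1\rho,$$
where $C_1\geq1$ is so large that $v\leq w$ on $\{s=r\}$. With $t=s/(s+A)$, a direct computation gives
$$\Delta v=\frac43\cdot\frac{1+t+2t^2}{t}\,v^2\geq5v^2,\qquad|\nabla v|\leq\frac83(s+A)v^2 .$$
So $L^bv\geq2v^2$ on $\{r\leq s\leq s_0\}$, where $s_0>0$ only depends on $b$. The comparison principle gives $w\geq v-s_0^{-2}$ on this annulus. Consequently there is a fixed $s_1>0$ such that
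\begin{equation}\label{killing}
4w\geq2.5\,s^{-2}\qquad\text{and}\qquad L^bs^{-2.1}\leq4w\,s^{-2.1}\qquad\text{for }10A\leq s\leq s_1 .
\end{equation}
For the second inequality, we used $\frac12\Delta s^{-2.1}=2.205\,s^{-4.1}$.

\medskip
\noindent$\bullet$ {\it Step II: the cost of reaching $z$.} Let $\tau$ be the hitting time of $\Bb(z,10A)$. We set
$$H(x')=\bE_{x'}\Big[\exp\Big(-4\int_0^\tau w(\xi_t)dt\Big);\,\tau<\infty\Big],$$
and we let $H^*(s)$ be the supremum of $H$ on the circle of radius $s$. By the Markov property, $H^*$ is nonincreasing. By (\ref{killing}) and optional stopping, $H\leq(10A/s)^{2.1}+H^*(s_1)$ on the annulus. At $s=s_1/2$, the killing in (\ref{killing}) allows us to multiply the last term by a constant $1-c<1$. Since $H^*(s_1)\leq H^*(s_1/2)$, we get $H^*(s_1)\leq C\rho^{2.1}$. Therefore
\begin{equation}\label{cost}
H\leq C\big(\rho/(s\wedge1)\big)^{2.1}.
\end{equation}

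\noindent$\bullet$ {\it Step III: summation.} Fix $R>1$ and put $t_n=r^{4/3}$ and $\varepsilon=r^{3/4}$. Let $Y_z$ be the length of the set of $y\in T_n$ such that $t_n\leq|y|\leq R$ and $|W(y)-z|\leq5\rho$. If $z$ is not heavy, then $e^{1-l_z/(r\rho)}\geq1$. In the many-to-one formula for the tree in (T1), side trees branch off the spine at rate $4q$. Hence
$$\bN^b_x(Y_z\,;\,z\text{ not heavy})\leq e\,q\,\bE_x\Big[\int_{t_n}^R\un_{\{|\xi_t-z|\leq5\rho\}}\exp\Big(-4\int_0^tw(\xi_{t'})dt'\Big)dt\Big].$$
From any starting point, the expected time spent in $\Bb(z,5\rho)$ before time $R$ is at most $C\rho^2\log(1/r)$. If $|z-x|\geq\varepsilon$, we use (\ref{cost}) at $x$. If $|z-x|<\varepsilon$, we use it at the exit point of $B(x,2\varepsilon)$. This exit occurs before time $t_n$, except with probability at most $C\exp(-cr^{-1/6})$. Thus, for $|z-x|\leq R$,
$$\bN^b_x(Y_z\,;\,z\text{ not heavy})\leq Cq\rho^2\log(1/r)\Big(\frac{\rho}{|z-x|\vee\varepsilon}\Big)^{2.1}.$$
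The sum over these $z\in\Gamma_n$ is at most $Cr^{-4}\rho^{4.1}\varepsilon^{-0.1}\log(1/r)\leq Cr^{0.02}$, which is summable in $n$. Since $R$ is arbitrary, this settles the part of $E_n$ above height $t_n$.

By (T2), the conditional mean given $T_{n_0}$ of the length of $T_n$ below height $t_n$ is $O(t_n+qt_n^2)=O(r^{2/3})$. This is also summable. \cqfd

We now prove Theorem \ref{planar}. Fix $j\geq n_0$ and define an embedding $X=X^j$ as follows. The drift is $b$ on $T_j$. For $n\geq j$, a tree grafted at step $n$ is \emph{switched}, which means that it receives the drift $b'$, if its grafting point is buried at step $n$ or belongs to a switched tree. All other trees receive the drift $b$. Thus $X=W$, except on certain components of the sets $\cT\setminus T_n$, $n\geq j$. Each of these components is attached at a point $y$ that is buried at step $n$ and satisfies $X(y)=W(y)$.

\medskip
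\noindent$\bullet$ {\it The law of $X(\cT)$ is absolutely continuous with respect to that of $\cR$ under $\bN^{b'}_x$.} Given $\cG_n$, the unswitched length added at step $n\geq j$ has mean at most $\kappa^2\ell(E_n)$. By Lemma \ref{exposed}, the total unswitched length is almost surely finite.

Now condition on $\cT$ and on all the $T_n$. We list the edges step by step, with parents before children. Concatenating the increments of $Z$ along this list gives a planar Brownian motion. The process $X$ solves (\ref{sde}) with the drift $b'$ everywhere, provided that this Brownian motion is shifted by the integral of $(b-b')(X)$ over the unswitched edges. This shift is adapted and its energy is almost surely finite. The shifted path therefore has a law that is absolutely continuous with respect to Wiener measure \cite[Chapter 7]{LS}. The claim follows.

\medskip
\noindent$\bullet$ {\it We have $\bP(X^j(\cT)=W(\cT))\to1$ as $j\to\infty$.} By (T2), (T3) and the Borel--Cantelli lemma, the components of $\cT\setminus T_n$ have height at most $n^2r_n^2$ for large $n$. The process $Z$ is H\"older continuous and the drifts are bounded. So for large $n$, the image of each such component by any embedding has diameter at most $\rho_n$. With probability tending to $1$, this holds for all $n\geq j$, and the conclusion of Lemma \ref{cover} holds for both $W$ and $X$. On this event, we claim that
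\begin{equation}\label{both}
B(W(y),4\rho_n)\subset W(\cT)\cap X(\cT)\qquad\text{whenever $y$ is buried at a step }n\geq j .
\end{equation}

We argue by induction on $n$. A point $v$ of the ball in (\ref{both}) belongs to $B(z,r_n)$ for some $W$-heavy $z\in\Gamma_n$, so $v\in W(\cT)$. If no point of $T_n\cap W^{-1}(B(z,r_n))$ is switched, then $z$ is also $X$-heavy and $v\in X(\cT)$. Otherwise, there is a point $y'$ buried at a step $k$ with $j\leq k<n$ such that $|v-W(y')|\leq2r_n+\rho_k<4\rho_k$. Then $v\in X(\cT)$ by the induction hypothesis. This proves (\ref{both}).

On each component where $X$ and $W$ may differ, both of them take their values in one of the balls (\ref{both}). Hence $X(\cT)=W(\cT)$.

\medskip
Finally, let $\mathcal A$ be a null set for the law of $\cR$ under $\bN^{b'}_x$. The two claims give
$$\bP(W(\cT)\in\mathcal A)\leq\bP(X^j(\cT)\in\mathcal A)+\bP(X^j(\cT)\neq W(\cT))\longrightarrow0 .$$
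This completes the proof of Theorem \ref{planar}. \cqfd

\subsection{Proof of Theorem \ref{high}}

Suppose that the measures (\ref{two}) are not mutually singular on some Borel class $\mathcal A$ of compact sets. Then some probability measure on $\mathcal A$ is dominated by a multiple of each of them. By gluing conditional laws given the range, we can construct two snakes on one probability space, with laws dominated by multiples of $\bN_{x_0}$ and $\bN_{f(x_0)}$, such that
$$\cR'=f(\cR)\in\mathcal A .$$
We may assume that $\cR$ lies in a fixed compact set $D_0\subset D$. Lemma \ref{wave} applies to both snakes.

The occupation measures satisfy $\cM'=f_*(\varrho\cM)$ for some density $\varrho$. If $d=4$, then (O2) gives $\varrho=|\det Df|$, because replacing $\varepsilon$ by a constant multiple does not change the limit in (O2). If $d\geq5$, then (O1) shows that $\varrho$ is bounded above and below by positive constants, since the gauge is regularly varying with index $4$. In both cases, $\varrho=|f'|^4$ if $f$ is conformal.

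Let $Q$ be a closed ball in $D\setminus\{x_0\}$ and let $\varphi\geq0$ be smooth with support in $Q$. Given a smooth weight $w$, a Schwartz function $k$ and $x\in Q$, let $k^\sharp(z)$ be the Taylor polynomial in $r$, of large fixed order, of
$$w(x+rz)\;k\big((f(x+rz)-f(x))/r\big).$$
Its leading term is $w(x)k(Df(x)z)$. Every coefficient is a finite sum of polynomials in $z$ times derivatives of $k$ at $Df(x)z$. So the spectrum of $k^\sharp$ lies in the image of the spectrum of $k$ by $Df(x)^T$. We use Taylor's formula for $|z|\leq r^{-1/4}$ and the decay of $k$ for larger $z$. This shows that, for any prescribed $n$,
\begin{equation}\label{pull}
w\cdot(k^{f(x),r}\circ f)=(k^\sharp)^{x,r}+O(r^n)\qquad\text{uniformly on }D_0 .
\end{equation}

\noindent$\bullet$ {\it Step I: $f$ is conformal at every point of $\cR$.} Let $k$ have compact spectrum in $\bR^d\setminus\{0\}$. For a bounded function $g$, we put
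$$\mathcal E_r(g)=r^{4-d}\int\varphi(x)\,\big|\langle\cM,\,g\cdot(k^{f(x),r}\circ f)\rangle\big|^2dx .$$
Let $g$ be smooth and deterministic. We use (\ref{pull}) with $w=g$ and apply Lemma \ref{wave} to $k^\sharp$ and its conjugate. This gives, in probability,
\begin{equation}\label{limE}
\mathcal E_r(g)\longrightarrow4\int\varphi(x)g(x)^2\,\|G(k\circ Df(x))\|_2^2\;\cM(dx).
\end{equation}

We need (\ref{limE}) for $g=\varrho$, which may be random if $d\geq5$. In that case, H\"older's inequality gives $\langle\cM,|g|\zeta^{x,r}\rangle^2\leq\langle\cM,g^4\zeta^{x,r}\rangle^{1/2}\langle\cM,\zeta^{x,r}\rangle^{3/2}$. By Cauchy--Schwarz,
$$\mathcal E_r(g)\leq C\|g\|^2_{L^4(\cM)}\Big(r^{4-d}\int_Q\langle\cM,\zeta^{x,r}\rangle^3dx\Big)^{1/2}.$$
The last factor is tight by (\ref{mombound}), and $\mathcal E_r^{1/2}$ is a seminorm. Approximating $\varrho$ in $L^4(\cM)$ by members of a countable family of smooth functions, we get (\ref{limE}) for $g=\varrho$.

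On the other hand, we can apply Lemma \ref{wave} to the second snake, after the change of variable $x'=f(x)$. This gives
$$\mathcal E_r(\varrho)\longrightarrow4\|Gk\|_2^2\int\varphi\,\varrho\,|\det Df|^{-1}d\cM .$$
We compare the two limits for countably many $\varphi$ and $k$, using Plancherel's formula. Almost surely, for $\cM$-almost every $x$ and all $k$ in our countable family,
$$\varrho(x)\int|\hat k(\xi)|^2\,|Df(x)^T\xi|^{-4}d\xi=\int|\hat k(\xi)|^2\,|\xi|^{-4}d\xi .$$
Letting the spectrum of $k$ shrink to a point, we find $|Df(x)^T\xi|=\varrho(x)^{1/4}|\xi|$ for all $\xi$. So $f$ is conformal $\cM$-almost everywhere, and by continuity on all of $\cR$. This proves the first assertion of the theorem.

\medskip
\noindent$\bullet$ {\it Step II: detecting the drift.} Let $d\neq6$, and let $f$ be a M\"obius map that is not a similarity. Then $b_f$ vanishes nowhere. We take $w=|f'|^4$ and three functions $k=(k_1,k_2,k_3)$ that satisfy the spectral condition. We apply Lemma \ref{wave} to the second snake with $k$, and to the first snake with $k^\sharp=(k_1^\sharp,k_2^\sharp,k_3^\sharp)$. By (\ref{pull}), the triple products agree up to a negligible error. Subtracting, we get
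\begin{equation}\label{diffF}
r^{3-d}\int\varphi(x)\,\big\langle\cM,(F[k]^\sharp-F[k^\sharp])^{x,r}\big\rangle\,dx\longrightarrow0\qquad\text{in probability.}
\end{equation}

For $b\in\bR^d$, let $G_b$ be the Fourier multiplier $\hat G_b(\xi)=2/(|\xi|^2-2ib\cdot\xi)$. Let $F_b[\,\cdot\,]$ be defined by (\ref{defF}) with $G_b$ in place of $G$. Let $h$ be a Schwartz function with compact spectrum in $\bR^d\setminus\{0\}$, and let $v$ be the Taylor polynomial of
$$|f'(x+rz)|^2\,(Gh)\big((f(x+rz)-f(x))/r\big).$$
We apply (\ref{cov}) to the conformal map $z\mapsto(f(x+rz)-f(x))/r$. It gives $\frac12\Delta v+rb_f(x)\cdot\nabla v=-h^\sharp+O(r^2)$, that is, $v=G_{rb_f(x)}h^\sharp+O(r^2)$ in the Schwartz space. The product of two weights $|f'|^2$ is $w$. So, by induction in (\ref{defF}),
$$F[k]^\sharp=F_{rb_f(x)}[k^\sharp]+O(r^2).$$
Therefore (\ref{diffF}) says that $\langle\cM,\varphi\tau\rangle=0$ almost surely, where
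$$\tau(x)=\frac{d}{dt}\Big|_{t=0}\int F_{tb_f(x)}[k^0](z)\,dz,\qquad k^0_i=|f'(x)|^4\,k_i\circ Df(x).$$

Up to a positive constant, $\int F_b[k^0]$ is the integral over $\{\xi_1+\xi_2+\xi_3=0\}$ of $\prod_j\hat k^0_j(\xi_j)$ times
$$\prod_j\hat G_b(\xi_j)\;\sum_l\hat G_b(-\xi_l).$$
The part of this last expression that is linear in $b$ equals
$$\frac{32\,i}{\prod_j|\xi_j|^2}\sum_{j\neq l}\frac{b\cdot\xi_j}{|\xi_j|^2|\xi_l|^2}=-\frac{32\,i}{\prod_j|\xi_j|^4}\sum_l(b\cdot\xi_l)\,|\xi_l|^2 .$$
At $(\xi_1,\xi_2,\xi_3)=(b,b,-2b)$, the last sum is $-6|b|^4$, and no proper partial sum of the $\xi_j$ vanishes.

Fix $x_1\in D\setminus\{x_0\}$ and take $b=b_f(x_1)$. We choose the $\hat k_j$ to be nonnegative bump functions concentrated near $(Df(x_1)^T)^{-1}\xi_j$. Then the imaginary part of $\tau$ is positive near $x_1$. Hence $\cM$ almost surely gives no mass to a neighbourhood of $x_1$. As $x_1$ is arbitrary and $\cM$ is diffuse, we get $\cM=0$, which is absurd. This proves the second assertion. \cqfd

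\subsection{Proof of Theorem \ref{low}}

We assume that the measures (\ref{two}) have the same null sets, and we use the notation of Section \ref{estlow}. Let $Q$ be a small enough closed ball in $D\setminus\{x_0\}$. We shall freely multiply $r$ by constants, which changes $\omega$ by a bounded factor.

\begin{lemma}\label{test}
There is no family $(A_x,A'_x)_{x\in Q}$ with both of the following properties.
\begin{itemize}
\item[(a)] It satisfies {\rm(H1)} with $\theta=0$.
\item[(b)] The family $(f(A_x),f(A'_x))$, indexed by $f(x)\in f(Q)$, satisfies {\rm(H1)} and {\rm(H2)} with some $\theta$ such that $\theta r^{\alpha-\beta}\to\infty$.
\end{itemize}
\end{lemma}
\pf let $S(K)$ be the statistic (\ref{stat}) with $\varphi=1$ and with $K$ in place of $\cR$. It is also the statistic of $f(K)$ for the image family, with a Jacobian as the weight. Let $\mathcal A_r=\{f(K):S(K)\geq c\,\theta r^\alpha\}$. By Lemma \ref{second}, the first measure in (\ref{two}) gives $\mathcal A_r$ a mass $O((\theta r^{\alpha-\beta})^{-2})$, which tends to $0$. If $c$ is small, the second measure gives it a mass at least $c$. All the $\mathcal A_r$ lie in one class on which both measures are finite. This contradicts absolute continuity. \cqfd

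We first show that $f$ is conformal. If it is not, there are a ball $Q$ and unit vectors $e,e'$ such that $|Df\,e|\geq(1+c)|Df\,e'|$ on $Q$. Take $A_x=\{x\pm re\}$ and $A'_x=\{x\pm re'\}$. These sets have the same coefficients $m$ and $a$, so (a) holds by Lemma \ref{expand}(ii). Their images are two-point sets, and $m(f(A_x))-m(f(A'_x))$ is positive and of order $r^\alpha$. By Lemma \ref{expand}(i) and because $\alpha<1$, (b) holds with $\theta=1$. This contradicts Lemma \ref{test}.

\medskip

From now on $d=3$, and we suppose that $f$ is a M\"obius map which is not a similarity. We write $\iota_z(x)=(x-z)/|x-z|^2$. By (\ref{exact}), we may compose $f$ with similarities and assume that $f=\iota_0$. For a compact set $K$ with at least two points and for $z\notin K$, we put
$$H_K(z)=m(\iota_zK)^{1/\alpha}.$$
We shall derive a deterministic identity for $H_K$, and then exhibit sets that violate it.

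\begin{lemma}\label{gradient}
Under our assumption, $H_K$ is differentiable off $K$ and $\nabla\log H_K(z)=2\,a(\iota_zK)$.
\end{lemma}
\pf let $B=\mathsf B(K)$. We first prove that
\begin{equation}\label{contact}
H_K(z)/H_B(z)=1+o(1/|z|)\qquad\text{as }|z|\to\infty .
\end{equation}
By scaling, we may assume that $K\cup B\subset\Bb(0,1/2)$. Put $r=1/|z|$ and $\theta=|H_K(z)/H_B(z)-1|$, and suppose that $\theta\geq cr$ along a sequence.

Let $J$ be $\iota_z$ followed by the similarity that makes $J(0)=0$ and $DJ(0)=\mathrm{Id}$. Let $R=r^{-1/3}$. On $B(0,R)$, we have $|J'|=1+O(rR)$ and $J(x)=x+O(r|x|^2)$. The Kelvin transform $v=|J'|^{1/2}u_{JK}\circ J$ solves $\Delta v=4|J'|^{3/2}v^2$. So $(1-CrR)v$ is a subsolution of $\Delta u=4u^2$ in $B(0,R)\setminus K$. By (\ref{basic}), it is at most $u_K+CR^{-2}$ on $B(0,3)$. The same argument applies to $J^{-1}$ and $JK$. With interior gradient bounds, we get
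$$\|u_{JK}-u_K\|\leq C(rR+R^{-2})\leq Cr^{2/3},$$
and likewise for $B$. By Lemma \ref{expand}(i), the centres and radii of the balls $\mathsf B(JK)$ and $JB$ differ by $O(r^{2/3})$. In particular $\theta\to0$, and $\mu:=m(JK)-m(JB)$ has absolute value of order $\theta$. We apply Lemma \ref{expand}(ii) to $JK$ and $\mathsf B(JK)$, and Lemma \ref{expand}(i) to the two balls. For $|x|\geq2$, this gives
\begin{equation}\label{signal}
u_{JK}(x)-u_{JB}(x)=\mu|x|^{-p}+O\big(r^{2/3}|x|^{-3}+|x|^{-2-\beta}\big).
\end{equation}
Passing to a subsequence, we may assume that $\mu$ has a constant sign.

For $x\in Q$, choose measurably a similarity $T_x$ with $T_x(0)=x$ and $T_x(z)=0$. Its ratio is $|x|r$. The sets $A_x=T_xK$ and $A'_x=T_xB$ satisfy (a) by Lemma \ref{expand}(ii). The M\"obius map $f\circ T_x$ has its pole at $z$. It is therefore $J$ followed by a similarity, which sends $0$ to $f(x)$ and has a ratio of order $r$.

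For $0<t\leq1$, we have $r^{2/3}t\leq rt^\alpha+t^\beta$, as one sees by separating the cases $t\geq r$ and $t<r$. Thus (\ref{signal}) implies (H1) for the image family. Since $1+\alpha<\beta<5/3$, both $r^\beta$ and $r^{5/3}$ are $o(\theta r^\alpha)$. So (\ref{signal}) also implies (H2), after exchanging $A_x$ and $A'_x$ if $\mu<0$. This contradicts Lemma \ref{test} and proves (\ref{contact}).

\medskip
Now fix $z\notin K$. Let $K^*=\iota_zK$, and let $\Bb(a,t)$ be its equivalent ball. For a small vector $\varepsilon$, put $z^*=\varepsilon/|\varepsilon|^2$. The map $\iota_{z+\varepsilon}\circ\iota_z^{-1}$ is $\iota_{z^*}$ followed by a similarity with ratio $|z^*|^2$. The image of $\Bb(a,t)$ by $\iota_{z^*}$ has radius $t/(|z^*-a|^2-t^2)$. Applying (\ref{contact}) to $K^*$, we get
$$H_K(z+\varepsilon)=|z^*|^2H_{K^*}(z^*)=H_K(z)\,\frac{|z^*|^2\,(1+o(|\varepsilon|))}{|z^*-a|^2-t^2}=H_K(z)\big(1+2a\cdot\varepsilon+o(|\varepsilon|)\big).$$
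This is the desired formula. \cqfd

We now reach a contradiction. Let $y_1=(t,0,0)$ and $y_2=(-t,0,0)$, with $t<1$ close to $1$. We set
$$K_0=\bS\setminus B(o,\delta),\qquad K_1=K_0\cup\{y_1\},\qquad K_2=K_0\cup\{y_2\}.$$
Fix a smooth path $\gamma$ in $\{|z|>1\}$ from $z_0=(0,2,0)$ to $z_1=(1/t,0,0)$. For $z\in\gamma$, let $g_z$ be $\iota_z$ followed by a similarity, chosen so that $g_z$ preserves the unit ball and fixes $o$. Then $g_zK_0$ is the sphere minus a cap contained in $B(o,C\delta)$, and the points $g_z(y_i)$ stay in a compact subset of the open ball.

The points $y_1$ and $z_1$ are symmetric with respect to $\bS$, so $g_{z_1}(y_1)=0$. The points $y_1$ and $y_2$ lie on a common horosphere based at $o$. Hence $y=g_{z_1}(y_2)$ lies on the horosphere through the origin, which means that $1-|y|^2=|y-o|^2$. As $t\to1$, the hyperbolic distance between $y_1$ and $y_2$ tends to infinity, so $|y|\to1$. We fix $t$ so that Lemma \ref{cavity}(ii) applies to $y$.

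Let $\eta\in(0,1)$ and take $\delta$ small. The constants below depend neither on $\eta$ nor on $\delta$. For $z\in\gamma$, let $m_i$ and $a_i$ be the coefficients of $g_zK_i$, and put
$$w_i=u_{g_zK_i}-u_{g_zK_0},\qquad e(z)=\log(m_1/m_0),\qquad F(z)=\log(m_2/m_1).$$
The $m_i$ are bounded above and below by positive constants, and so are the ratios of the similarities used to define $g_z$. Moreover $m_i/m_j=(H_{K_i}(z)/H_{K_j}(z))^\alpha$. By Lemma \ref{gradient} and Lemma \ref{expand}(i) and (iii),
$$|\nabla e|\leq C|a_1-a_0|\leq C\|w_1\|\leq C(m_1-m_0)\leq Ce .$$
Hence $0<e\leq Ce(z_1)$ on $\gamma$.

The ratio $w_2/w_1$ tends to $k=(m_2-m_0)/(m_1-m_0)$ at infinity. By Lemma \ref{cavity}(i), it is within a factor $1+\eta$ of $k$ on $\{|x|>1\}$. So $|w_2-w_1|\leq(2|k-1|+\eta)w_1$ there. Using Lemmas \ref{gradient} and \ref{expand} again, we obtain
$$|\nabla F|\leq C\|w_2-w_1\|\leq C\big(|m_2-m_1|+\eta(m_1-m_0)\big)\leq C\big(|F|+\eta\,e(z_1)\big).$$
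The reflection in the plane $\{x_1=0\}$ fixes $z_0$ and exchanges $K_1$ and $K_2$, so $F(z_0)=0$. Gronwall's lemma gives $|F(z_1)|\leq C\eta\,e(z_1)$.

However, Lemma \ref{cavity}(ii) shows that $k\geq2$ at $z_1$. Thus $m_2-m_1\geq m_1-m_0$ there, and $F(z_1)\geq c\,e(z_1)$. For small $\eta$, this is a contradiction. Theorem \ref{low} is proved. \cqfd

\section{Proof of Theorem \ref{main}}\label{last}

If $f$ is a similarity, or if $d=6$ and $f$ is conformal, the measures (\ref{two}) are proportional by (\ref{exact}).

Let $d=2$ and let $f$ be conformal. Take $D_0\ni x_0$ and $b$ as in Lemma \ref{reduc}. By Theorem \ref{planar}, the measures
$$\bN_{x_0}(f(\cR)\in\cdot\,;\,\cR\subset D_0)\qquad\text{and}\qquad\bN^b_{x_0}(f(\cR)\in\cdot\,;\,\cR\subset D_0)$$
have the same null sets. By Lemma \ref{reduc}, these are also the null sets of $\bN_{f(x_0)}(\cR\in\cdot\,;\,\cR\subset f(D_0))$. Since $\cR$ is compact, letting $D_0$ increase to $D$ shows that the measures (\ref{two}) have the same null sets.

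Conversely, assume that they have the same null sets. If $d\in\{2,3\}$, Theorem \ref{low} gives the conclusion. Let $d\geq4$. The set of points at which $f$ is not conformal is open. If it were nonempty, $\cR$ would meet it with positive $\Lambda^D_{x_0}$-measure, contrary to the first part of Theorem \ref{high}. So $f$ is conformal. If $d\neq6$, the second part of Theorem \ref{high} shows that $f$ is a similarity. \cqfd

\end{document}
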